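\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\DeclareMathOperator{\dv}{div}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}

\begin{document}
\title[A convex conformal method]{A Convex Conformal Method for the Vacuum Einstein Constraint Equations with Arbitrary Mean Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Far from constant mean curvature, the equations of the conformal method may have no solution or several. We show that the dominant energy condition is convex in the conformal factor and the trace-free second fundamental form, once the mean curvature is prescribed as a conformal density of weight $-1$. This leads to an elliptic system of thin sandwich type which produces every vacuum initial data set on a compact manifold. Its timelike solutions determine the initial data uniquely, whatever the mean curvature, the Yamabe invariant and the size of the data, and we obtain a global parameterization by an open set of seed data. In dimension three, we give a necessary and sufficient condition for solvability and prove that uniformly timelike solutions cannot blow up.
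\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}

A spacelike hypersurface $M$ of an $(n+1)$-dimensional space-time, $n\ge3$, inherits a metric $\hat g$ and a second fundamental form $\hat K$, with mean curvature $\tau=\operatorname{tr}_{\hat g}\hat K$. The Einstein equations express the energy and momentum densities on $M$ as
\begin{equation}\label{densities}
\hat\mu=\tfrac12\big(R_{\hat g}-|\hat K|_{\hat g}^2+\tau^2\big),\qquad \hat J=\dv_{\hat g}\hat K-d\tau .
\end{equation}
The initial data $(\hat g,\hat K)$ satisfy the \emph{dominant energy condition} if $\hat\mu\ge|\hat J|_{\hat g}$, and the \emph{vacuum constraint equations} if $\hat\mu=0$ and $\hat J=0$. A basic problem is to describe all vacuum initial data by freely chosen quantities; see the survey \cite{BI}.

The usual tool is the conformal method of Lichnerowicz, Choquet-Bruhat and York. One fixes a metric $g$, the function $\tau$ and a transverse-traceless tensor $\sigma$, and solves the constraints for $\varphi>0$ and $W$ in the ansatz
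\[
\hat g=\varphi^{\frac4{n-2}}g,\qquad \hat K=\frac\tau n\hat g+\varphi^{-2}(\sigma+LW),\qquad LW_{ij}=\nabla_iW_j+\nabla_jW_i-\frac2n(\dv W)g_{ij}.
\]
On compact manifolds this gives a complete description of the constant mean curvature (CMC) data \cite{Isenberg}, and it extends to the near-CMC case \cite{IM}. For general $\tau$, solutions exist when the Yamabe invariant is positive and $\sigma$ is small \cite{HNT,Maxwell09}, with uniqueness under a bound on the volume (see \cite{CG}). They also exist when $\tau$ has no zero and the limit equation of Dahl--Gicquaud--Humbert \cite{DGH} has only the trivial solution.

Beyond these regimes the method breaks down. After a model problem of Maxwell \cite{Maxwell11}, Nguyen \cite{Nguyen,Nguyen2} found far-from-CMC seed data with no solution and others with at least two. Dilts--Holst--Kozareva--Maxwell \cite{DHKM} observed folds and blow-up numerically in every Yamabe class, and asked whether non-CMC data admit a suitable alternative parameterization. Maxwell's drift method \cite{Drift,HMM} is one candidate, but no global uniqueness theorem is known for it. More recently, Gicquaud--Gl\"ockle \cite{GG} proved that the space of vacuum data is not contractible on many manifolds of dimension $n\geq 6$, so that a global parameterization must in general discard part of the seed data.

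A second family of methods prescribes a configuration and its time derivative, and solves for the lapse and shift as well. For Wheeler's thin sandwich problem, uniqueness \cite{BO} and local solvability \cite{BF} are known under sign conditions on the curvature. The extended conformal thin sandwich system \cite{PY03} is widely used in numerical relativity, but Pfeiffer--York \cite{PY05} found numerically that its solutions are not unique, even for maximal data.

In this article we give a system of the second kind that reaches all vacuum data and has unique solutions, with no near-CMC, curvature or smallness assumption. It rests on a convexity property of \eqref{densities} which, to our knowledge, has not been noticed before.

\subsection{Statement of results}

Let $M$ be a compact connected manifold without boundary, of dimension $n\ge3$, and set $\kappa=\frac{n-1}n$. Tensors are smooth and carry the $C^\infty$ topology unless we say otherwise. Our seed data are
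\begin{equation}\label{seed}
\begin{aligned}
&\bullet~\mbox{a Riemannian metric $g$ and a function $m$,}\\
&\bullet~\mbox{a function $b$ and a symmetric trace-free $(0,2)$-tensor $B$.}
\end{aligned}
\end{equation}
Norms, integrals and operators refer to $g$, and $\Delta=\nabla^*\nabla$ is nonnegative. We look for initial data of the form
\begin{equation}\label{ansatz}
\hat g=v^{-2}g,\qquad \hat K=v^{-2}\Big(A+\frac{mv}{n}\,g\Big),
\end{equation}
where $v>0$ and $A$ is symmetric and trace-free. Thus $\tau=mv$. The metric $\tau^2\hat g=m^2g$ is prescribed, rather than $\tau$ itself. The conformal transformation laws give $\hat\mu=v\cH$ and $\hat J=\cM$, where
\begin{equation}\label{HM}
\begin{aligned}
\cH&=\tfrac12(R+\kappa m^2)v-(n-1)\Delta v-\frac{n(n-1)|dv|^2+|A|^2}{2v},\\
\cM&=\dv A-\frac nv\,A(\nabla v,\cdot)-\kappa\,d(mv).
\end{aligned}
\end{equation}
Write $z=(v,A)$ and $\Phi(z)=(\cH,\cM)$. Since $|\hat J|_{\hat g}=v|\cM|$, the dominant energy condition defines the set
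\[
\cC=\big\{z=(v,A)~\big|~v>0,\ \cH\ge|\cM|\big\}.
\]
We call the seed data \emph{admissible} if $\cH>|\cM|$ everywhere for some $z$. This depends only on $(g,m)$. It holds for instance if $R+\kappa m^2>2\kappa|dm|$, and for $m\equiv0$ it means that $g$ has positive Yamabe invariant.

For a pair $\xi=(N,X)$ made of a function and a vector field, put $\langle\xi,\Phi\rangle=N\cH+\cM(X)$ and
\begin{equation}\label{F}
F(z)=\int_M\Big(\tfrac12(v-b)^2+\tfrac12|A-B|^2+\tfrac1nv^{-n}\Big),\qquad
\cL(z,\xi)=F(z)-\int_M\langle\xi,\Phi(z)\rangle .
\end{equation}
Our equations state that $(z,\xi)$ is a critical point of $\cL$. With $p=dv/v$ and $a=A/v$, they read
\begin{subequations}\label{CE}
\begin{gather}
\cH=0,\qquad \cM=0,\label{CEa}\\
\Big(1+\frac Nv\Big)A+\frac12v^{-n}L(v^nX)=B,\label{CEb}\\
\begin{aligned}
(n-1)\Delta N&-n\dv\big((n-1)Np+a(X,\cdot)\big)-\kappa m\dv X-n\,a(p,X)\\
&-\frac N2\big(R+\kappa m^2+n(n-1)|p|^2+|a|^2\big)=b-v+v^{-n-1}.
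\end{aligned}\label{CEc}
\end{gather}
\end{subequations}
After eliminating $A$ by \eqref{CEb}, this is an elliptic system for $(v,N,X)$. Every solution gives vacuum data through \eqref{ansatz}.

The function $\alpha=v^{n-1}N$ and the vector field $\beta=v^nX$ are a lapse and a shift. Indeed, \eqref{CEb} says that the conformal class of $\hat g$ has velocity $2v^n(B-A)$ in the corresponding evolution. The time flow is future timelike when $|\beta|_{\hat g}<\alpha$, that is when $|X|<N$, and we then call the solution \emph{timelike}. For $c\in(0,1)$ we say that $\xi$ is \emph{$c$-timelike} if
\[
N\ge c\qquad\mbox{and}\qquad|X|\le(1-c)N .
\]
This makes sense also when $N$ and $X$ are Radon measures, functions being identified with measures by the volume of $g$. Finally, a \emph{multiplier} is a pair of measures $\xi=(N,X)$ such that $|X|\le N$ and $\cL(z,\xi)\ge\inf_\cC F$ for all smooth $z$ with $v>0$.

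The following theorem is proved in Section 3.

\begin{Theorem}[\textbf{Convexity, uniqueness and existence}]\label{main}
Let seed data be given on $M$ as in \eqref{seed}.
\begin{itemize}
\item[(i)] The set $\cC$ is convex.
\item[(ii)] If $\cC\neq\emptyset$, all minimizing sequences of $F$ in $\cC$ converge in $L^2$ to the same limit $z_*$. This limit satisfies the dominant energy condition in the sense of distributions, and the map $(b,B)\mapsto z_*$ is $1$-Lipschitz in $L^2$. If the seed data are admissible, a multiplier exists.
\item[(iii)] If $(z,\xi)$ is a timelike solution of \eqref{CE}, then $z=z_*$ and $\xi$ is a multiplier. In particular, all timelike solutions of \eqref{CE} give the same initial data.
\item[(iv)] Let $n=3$ and let the seed data be admissible. Then \eqref{CE} has a timelike solution if and only if some multiplier $\xi$ is $c$-timelike for some $c>0$. In this case $(z_*,\xi)$ is smooth and solves \eqref{CE}. Moreover, for fixed $c$, the $c$-timelike solutions associated to a compact set of admissible seed data form a compact set.
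\end{itemize}
\end{Theorem}

In Section 4 we apply this to the parameterization problem. Fix a smooth positive density $\omega$ on $M$. Let $\mathcal S$ be the set of seed data such that $g$ has volume density $\omega$, and let
\[
\mathcal E=\big\{(\hat g,\hat K,\alpha,\beta)~\big|~(\hat g,\hat K)\mbox{ is vacuum},\ |\beta|_{\hat g}<\alpha\big\}.
\]
An element of $\mathcal E$ determines $(g,m,v,A)$ by \eqref{ansatz}, then $(N,X)$, and then $(b,B)$ by \eqref{CEb} and \eqref{CEc}. This defines an explicit differential operator $\Psi:\mathcal E\to\mathcal S$. Taking $\alpha=1$ and $\beta=0$, we see that \emph{every} vacuum initial data set comes from a timelike solution of \eqref{CE}.

Let $\cK(z)$ be the kernel of the formal adjoint of the linearization $D\Phi_z$, taken with $g$ and $m$ fixed. It is the solution space of an overdetermined elliptic system, and it contains the Killing initial data (KIDs). We call vacuum data \emph{regular} if $\cK(z)=\{0\}$, and we write $\mathcal E_{\rm reg}$ for the corresponding part of $\mathcal E$.

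\begin{Theorem}[\textbf{Global parameterization}]\label{chart}
\leavevmode
\begin{itemize}
\item[(i)] Two elements of $\mathcal E$ with the same image under $\Psi$ have the same $(\hat g,\hat K)$.
\item[(ii)] The map $\Psi$ is a homeomorphism from $\mathcal E_{\rm reg}$ onto an open subset $\mathcal U$ of $\mathcal S$. At every point of $\mathcal E_{\rm reg}$, the linearization of \eqref{CE} is invertible.
\item[(iii)] If $n=3$, then $\mathcal U$ consists of the admissible seed data in $\mathcal S$ that have exactly one multiplier, this multiplier being $c$-timelike for some $c>0$.
\item[(iv)] Regular data are open and dense among the vacuum data that have no KID and whose metric has no conformal Killing vector field.
\end{itemize}
\end{Theorem}

In particular, the folds and the blow-up of the usual conformal method disappear.

\begin{Corollary}[\textbf{Continuation of solutions}]\label{continuation}
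Let $n=3$ and let $(s_t)_{t\in[0,1]}$ be a continuous path of admissible seed data in $\mathcal S$, with $s_0\in\mathcal U$. If the path leaves $\mathcal U$, let $T$ be the first time at which it does so. Then the timelike solution of \eqref{CE} is unique and continuous in $t$ for $t<T$, and at least one of the following holds:
\begin{itemize}
\item[(i)] the lapse collapses or the time flow becomes null, in the sense that $\min_M\min\{N,1-|X|/N\}\to0$ as $t\to T$;
\item[(ii)] the seed data $s_T$ still have a timelike solution, which is not regular.
\end{itemize}
\end{Corollary}

We point out the limits of these results. As in every thin sandwich formulation, the seed data contain $n+1$ more functions than the vacuum data, which account for the lapse and shift. Not all admissible seed data give a vacuum solution, since $z_*$ may contain matter. The set $\mathcal U$ is described by a convex minimization problem and not by a closed formula, and we prove this description only for $n=3$.

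Several ingredients have precedents. When $\hat K=0$, the concavity of $\cH$ in $v$ is familiar from fully nonlinear Yamabe problems. Deforming initial data along the adjoint of the linearized constraints goes back to Fischer--Marsden \cite{FM} and Corvino--Schoen \cite{CS}. Once (i) is known, the Lipschitz bound in Theorem \ref{main}(ii) is Moreau's \cite{Moreau}. The second order estimate behind (iv) is similar in spirit to those used for mean field games \cite{LL}.

\section{Preliminaries}

We begin with the algebra behind Theorem \ref{main}. For a pair $\eta=(p,a)$ made of a $1$-form and a symmetric trace-free tensor, and for $\xi=(N,X)$, set
\[
|\eta|^2=n(n-1)|p|^2+|a|^2,\qquad q_\xi(\eta)=\frac N2|\eta|^2+n\,a(p,X).
\]
We also write $q_\xi(\cdot,\cdot)$ for the associated symmetric bilinear form.

\begin{Lemma}\label{key}
We have $\frac12(N-|X|)|\eta|^2\le q_\xi(\eta)\le\frac12(N+|X|)|\eta|^2$.
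\end{Lemma}

\begin{proof}
The eigenvalues of a trace-free symmetric tensor $a$ are at most $\sqrt\kappa\,|a|$ in absolute value. Since $n\sqrt\kappa=\sqrt{n(n-1)}$, we get
\[
n|a(p,X)|\le\sqrt{n(n-1)}\,|p|\,|a|\,|X|\le\tfrac12|X|\,|\eta|^2.\qedhere
\]
\end{proof}

To $z=(v,A)$ we associate $y=(dv,A)$ and $\eta=y/v$, and we use the same notation with primes or subscripts. For a variation $\dot z=(\dot v,\dot A)$ we put $\dot y=(d\dot v,\dot A)$ and $\dot\eta=(\dot y-\dot v\eta)/v$. By \eqref{HM},
\begin{equation}\label{split}
\langle\xi,\Phi(z)\rangle=\langle\xi,\Phi_1z\rangle-v\,q_\xi(\eta),
\end{equation}
where $\Phi_1$ is the linear operator
\[
\Phi_1z=\Big(\tfrac12(R+\kappa m^2)v-(n-1)\Delta v,\ \dv A-\kappa\,d(mv)\Big).
\]

\begin{Lemma}\label{taylor}
If $v,v'>0$, then at each point of $M$
\begin{align}
\langle\xi,D\Phi_z\dot z\rangle&=\langle\xi,\Phi_1\dot z\rangle-2q_\xi(\eta,\dot y)+\dot v\,q_\xi(\eta),\label{first}\\
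\big\langle\xi,\Phi(z')-\Phi(z)-D\Phi_z(z'-z)\big\rangle&=-v'q_\xi(\eta'-\eta),\label{exact}\\
\langle\xi,D^2\Phi_z(\dot z,\dot z)\rangle&=-2v\,q_\xi(\dot\eta).\label{second}
\end{align}
\end{Lemma}

\begin{proof}
Differentiating $v\,q_\xi(y/v)$ gives \eqref{first}. In particular $D\Phi_zz=\Phi(z)$, so the left-hand side of \eqref{exact} is
\[
\langle\xi,\Phi(z')-D\Phi_zz'\rangle=-v'q_\xi(\eta')+2v'q_\xi(\eta,\eta')-v'q_\xi(\eta).
\]
This proves \eqref{exact}. For $z'=z+\delta\dot z$ we have $\eta'-\eta=\delta v\dot\eta/v'$, and \eqref{second} follows as $\delta\to0$.
\end{proof}

Integrating \eqref{first} by parts shows that \eqref{CEb} and \eqref{CEc} together are the equation
\begin{equation}\label{adjoint}
DF(z)=D\Phi_z^*\xi .
\end{equation}
The tensor component of $D\Phi_z^*\xi$ is $-Na-\frac12v^{-n}L(v^nX)$.

\begin{Remark}
The variables \eqref{ansatz} are essential. Write $\hat g=e^{2u}g$ and $\hat K=e^u(a+\frac mng)$, and take $(e^{ku},e^{ku}a)$ as unknowns, with $k\neq0$. The quadratic form that replaces $q_\xi$ is nonnegative for all $|X|\le N$ exactly when $(n-1-k)^2\le n(n-2-2k)$, that is when $(k+1)^2\le0$. Our choice is $k=-1$.
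\end{Remark}

We next record two facts from elliptic theory.

\begin{Lemma}\label{linear}
Let $g$, $m$ and $z$ be smooth, with $v>0$.
\begin{itemize}
\item[(a)] The distributional solutions of $D\Phi_z^*\xi=0$ are smooth, and $\cK(z)$ has finite dimension. If $(g_j,m_j,z_j)\to(g,m,z)$, every $L^2$-bounded sequence $\xi_j\in\cK(z_j)$ subconverges smoothly to an element of $\cK(z)$. In particular $\dim\cK$ is upper semicontinuous.
\item[(b)] Every smooth $h$ orthogonal to $\cK(z)$ equals $D\Phi_z\dot z$ for some smooth $\dot z$ with $\|\dot v\|_{H^1}+\|\dot A\|_{L^2}\le C\|h\|_{H^{-1}}$.
\end{itemize}
\end{Lemma}

\begin{proof}
In the sense of Douglis--Nirenberg, the principal part of $D\Phi_z^*$ is $(N,X)\mapsto(-(n-1)\Delta N,-\frac12LX)$. Its symbol is injective, which gives (a).

The operator $\mathcal T(\dot v,W)=D\Phi_z(\dot v,LW)$ is elliptic of second order, so $\cK'=\ker\mathcal T^*\supset\cK(z)$ has finite dimension. The projection on $\cK'$ of the range of $D\Phi_z$ is the orthogonal complement of $\cK(z)$ in $\cK'$. We can therefore make $h$ orthogonal to $\cK'$ by subtracting $D\Phi_z\dot z_0$, with $\dot z_0$ in a fixed finite dimensional space of smooth pairs. Inverting $\mathcal T$ on the remainder gives (b).
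\end{proof}

Let $X\odot p$ be the trace-free part of $\frac12(X\otimes p+p\otimes X)$, and let $\theta=v/(v+N)$. Then \eqref{CEb} and the equation $\cM=0$ can be rewritten as
\begin{align}
A&=\theta\big(B-\tfrac12LX-n\,X\odot p\big),\label{A}\\
\tfrac12\dv(\theta LX)&=\dv\big(\theta B-n\theta\,X\odot p\big)-nA(p,\cdot)-\kappa\,d(mv).\label{X}
\end{align}
The operator $X\mapsto\dv(\theta LX)$ is strongly elliptic when $\theta>0$.

\begin{Lemma}\label{bootstrap}
A weak solution of \eqref{CE} with $v,N>0$, $(v,N,X)\in C^{1,\gamma}$ and $A\in C^{0,\gamma}$ is smooth. All its norms are bounded in terms of these norms, $\min v$ and the seed data.
\end{Lemma}

\begin{proof}
Suppose that $(v,N,X)\in C^{k,\gamma}$ and $A\in C^{k-1,\gamma}$. By Schauder theory, $\cH=0$ gives $v\in C^{k+1,\gamma}$. Then \eqref{X} gives $X\in C^{k+1,\gamma}$, \eqref{A} gives $A\in C^{k,\gamma}$, and \eqref{CEc} gives $N\in C^{k+1,\gamma}$.
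\end{proof}

Let $P_t=e^{-t\Delta}$ be the heat semigroup, acting on functions and on tensors. We use the domination inequality $|P_tT|\le P_t|T|$ (see \cite{HSU}) and the gradient estimate $|dP_tv|\le e^{Ct}P_t|dv|$, where $C$ depends on a lower bound for the Ricci curvature (see \cite{BGL}).

\begin{Lemma}\label{jensen}
Let $v\in H^1$ be positive almost everywhere, let $A\in L^2$, and put $z_t=P_tz$. For $r\geq 1$ and $0\le s<t$,
\[
v_t|\eta_t|^r\le e^{Cr(t-s)}P_{t-s}\big(v_s|\eta_s|^r\big).
\]
\end{Lemma}

\begin{proof}
The two estimates above give $|y_t|\le e^{C(t-s)}P_{t-s}|y_s|$. By H\"older's inequality, $(P_{t-s}|y_s|)^r\le v_t^{\,r-1}P_{t-s}(v_s|\eta_s|^r)$.
\end{proof}

Finally, we quote two classical results.

\begin{Proposition}[see {\cite[Section 8.3]{Luenberger}}]\label{lagrange}
Let $F$ be a convex function on a convex set $\Omega$, and let $\Phi$ be a map from $\Omega$ to a normed space $Z$ which is concave for the order defined by a convex cone $Z_+$. Assume that $\Phi(z_0)$ is interior to $Z_+$ for some $z_0$, and that $S=\inf\{F(z)\,|\,\Phi(z)\in Z_+\}$ is finite. Then there is $\xi\in Z^*$, nonnegative on $Z_+$, such that $F(z)-\xi(\Phi(z))\ge S$ on $\Omega$.
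\end{Proposition}

\begin{Proposition}[see \cite{FM,Moncrief}]\label{linstab}
If vacuum data on a compact manifold have no KID, then every smooth solution of the linearized constraint equations is tangent to a differentiable curve of smooth vacuum data.
\end{Proposition}

\section{Proof of Theorem \ref{main}}

We proceed in six steps. The first three are valid in every dimension.

\medskip
\noindent\textit{\textbf{Step 1.} Convexity.}
Fix $x\in M$ and $\xi$ with $|X|\le N$. By \eqref{exact} and Lemma \ref{key}, the function $z\mapsto\langle\xi,\Phi(z)\rangle(x)$ lies below each of its tangents, so it is concave on the convex set $\{v>0\}$. Taking $N=1$ and the minimum over $|X|\le1$, we see that $z\mapsto(\cH-|\cM|)(x)$ is concave. This proves (i).

\medskip
\noindent\textit{\textbf{Step 2.} The minimization problem.}
Let $S=\inf_\cC F\geq 0$. For $z,z'\in\cC$ and $t\in[0,1]$, Step 1 gives
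\begin{equation}\label{strong}
S\le F\big((1-t)z'+tz\big)\le(1-t)F(z')+tF(z)-\tfrac12t(1-t)\|z-z'\|_{L^2}^2 .
\end{equation}
Taking $t=\frac12$ shows that minimizing sequences are Cauchy in $L^2$ and have a common limit $z_*$. Letting $z'$ run through such a sequence and then letting $t\to0$, we obtain
\begin{equation}\label{growth}
F(z)\ge S+\tfrac12\|z-z_*\|^2_{L^2}\qquad\mbox{for all }z\in\cC .
\end{equation}
Replacing $(b,B)$ by $(b',B')$ changes $F$ by an affine function. Apply \eqref{growth} for each of the two functionals to a minimizing sequence of the other one, and add. This yields
\[
\|z_*'-z_*\|_{L^2}^2\le\big\langle(b'-b,B'-B),z_*'-z_*\big\rangle_{L^2},
\]
which gives the Lipschitz bound.

For $z\in\cC$, the inequality $\cH\ge0$ implies $\Delta v\le Cv$ and $\int v|\eta|^2\le C\int v$. By the local maximum principle, $\sup v\le C\|v\|_{L^2}$. Along a minimizing sequence $z_j$, the functions $v_j$ are therefore bounded in $L^\infty\cap H^1$, and $y_j\rightharpoonup y_*$ in $L^2$. By Fatou's lemma $F(z_*)\le S$, so that $v_*>0$ almost everywhere. If $\xi$ is smooth and $|X|\le N$, then
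\[
\int_Mv\,q_\xi(\eta)=\sup_{\zeta\in L^\infty}\int_M\big(2q_\xi(\zeta,y)-v\,q_\xi(\zeta)\big),
\]
so the left-hand side is lower semicontinuous along the sequence. Using \eqref{split}, we conclude that
\begin{equation}\label{weakDEC}
v_*\le C,\qquad\int_Mv_*|\eta_*|^2\le C,\qquad\int_M\langle\xi,\Phi(z_*)\rangle\ge0\quad\mbox{whenever }|X|\le N .
\end{equation}
The last inequality is the dominant energy condition in the sense of distributions.

Now assume that $\cH(z_0)-|\cM(z_0)|\ge\epsilon>0$ for some $z_0$. Apply Proposition \ref{lagrange} with $Z=C^0(M,\mathbb R\oplus T^*M)$ and $Z_+=\{(h,j)\,|\,h\ge|j|\}$. By the Riesz representation theorem we obtain a multiplier, which completes the proof of (ii). Any multiplier satisfies $\cL(z_0,\xi)\ge0$, hence
\begin{equation}\label{mass}
N(M)\le F(z_0)/\epsilon .
\end{equation}
The same $z_0$, with $A_0$ replaced by its trace-free part, serves for all nearby seed data. Thus the bounds \eqref{weakDEC} and \eqref{mass}, and the bound on $S$, are uniform on compact sets of admissible seed data.

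\medskip
\noindent\textit{\textbf{Step 3.} Uniqueness.}
Let $(z,\xi)$ be a timelike solution of \eqref{CE}, and let $z'$ be smooth with $v'>0$. We use successively the convexity of $v\mapsto v^{-n}$, equation \eqref{adjoint}, and \eqref{exact} with $\Phi(z)=0$:
\begin{equation}\label{calibration}
\begin{aligned}
F(z')-F(z)-\tfrac12\|z'-z\|_{L^2}^2&\ge DF(z)(z'-z)=\int_M\langle\xi,D\Phi_z(z'-z)\rangle\\
&=\int_M\langle\xi,\Phi(z')\rangle+\int_Mv'q_\xi(\eta'-\eta).
\end{aligned}
\end{equation}
The last integral is nonnegative by Lemma \ref{key}, and so is the previous one if $z'\in\cC$. Hence $z$ minimizes $F$ on $\cC$, that is $z=z_*$ and $F(z)=S$. For general $z'$, \eqref{calibration} gives $\cL(z',\xi)\ge S$. This proves (iii), and also the ``only if'' part of (iv).

\medskip
\noindent\textit{\textbf{Step 4.} A second order estimate.}
From now on $n=3$, the seed data are admissible, $\xi$ is a $c$-timelike multiplier and $z=z_*$. The positive constants $C$ and $t_0$ depend only on $c$ and the seed data, uniformly on compact sets of admissible seed data. We compare $z$ with its heat regularization. For $0<t\le t_0$ set $z_t=P_tz$ and $\xi_t=P_t\xi$. Then $0<v_t\le C$, the pair $\xi_t$ is smooth and $c$-timelike, and $\int N_t\le C$.

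We first claim that, for $t_0$ small enough,
\begin{equation}\label{pointwise}
|\eta_s|^2\le C\big(1+|\nabla\eta_s|\big)\qquad\mbox{on $M$, for }0<s\le t_0 .
\end{equation}
Indeed, $\cH(z)\ge0$ means that $v|\eta|^2\le(R+\kappa m^2)v-4\Delta v$ as distributions. Applying $P_s$ and Lemma \ref{jensen}, we get
\[
e^{-Cs}v_s|\eta_s|^2\le Cv_s-4\Delta v_s=v_s\big(C+4\dv p_s+4|p_s|^2\big).
\]
Since $4|p_s|^2\le\frac23|\eta_s|^2$, the claim follows.

Next we compute the evolution of $\Phi(z_s)$. Write \eqref{split} as $\Phi(z)=\Phi_1z-v\,\mathsf q(\eta)$, where $\mathsf q(\eta)=(\frac12|\eta|^2,3a(p,\cdot))$. This quadratic map is parallel. We have $(\partial_s+\Delta)v_s=0$, and by Bochner's formula $(\partial_s+\Delta)y_s=(-\mathrm{Ric}(dv_s),0)$. The chain rule, with the computation leading to \eqref{second}, gives
\[
(\partial_s+\Delta)\big(v_s\mathsf q(\eta_s)\big)=-2v_s\sum_i\mathsf q(\nabla_i\eta_s)+O\big(v_s|\eta_s|^2\big),
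\]
the sum being taken over an orthonormal frame. As $\Delta$ commutes with itself, the commutator $[\Delta,\Phi_1]$ involves at most two derivatives of $v$ and one derivative of $A$. Hence
\[
|(\partial_s+\Delta)\Phi_1z_s|\le C\big(v_s+|y_s|+|\nabla y_s|\big)\le Cv_s\big(1+|\eta_s|^2+|\nabla\eta_s|\big).
\]
Combining these with \eqref{pointwise} and Lemma \ref{key}, we find for $0<s<t$
\begin{equation}\label{duhamel}
\begin{aligned}
\frac d{ds}\int_M\langle\xi_{t-s},\Phi(z_s)\rangle&=\int_M\big\langle\xi_{t-s},(\partial_s+\Delta)\Phi(z_s)\big\rangle\\
&\ge\int_MN_{t-s}v_s\Big(c|\nabla\eta_s|^2-C\big(1+|\nabla\eta_s|\big)\Big)\\
&\ge\frac c2\int_MN_{t-s}v_s|\nabla\eta_s|^2-C .
\end{aligned}
\end{equation}
As $s\to0$, $v_s\mathsf q(\eta_s)$ converges in measure to $v\mathsf q(\eta)$. It is dominated by $CP_s(v|\eta|^2)$, which converges in $L^1$, so the convergence holds in $L^1$. Therefore the integral differentiated in \eqref{duhamel} tends to $\int\langle\xi_t,\Phi(z)\rangle$. This is at least $c^2\int\cH(z)\geq 0$, by \eqref{weakDEC} applied to $\xi_t-(c^2,0)$ and to $(1,0)$. Integrating \eqref{duhamel}, we obtain
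\begin{equation}\label{lower}
\int_M\langle\xi,\Phi(z_t)\rangle\ge c^2\int_M\cH(z)+\frac c2\int_0^t\!\!\int_MN_{t-s}v_s|\nabla\eta_s|^2\,ds-Ct .
\end{equation}

On the other hand,
\[
\frac d{ds}F(z_s)=-\|\nabla z_s\|_{L^2}^2+\big\langle\Delta(b,B),z_s\big\rangle_{L^2}-4\int_Mv_s^{-5}|dv_s|^2,
\]
and $\limsup_{s\to0}F(z_s)\le F(z)$ by Jensen's inequality. Thus
\begin{equation}\label{upper}
F(z_t)\le F(z)+Ct-4\int_0^t\!\!\int_Mv_s^{-5}|dv_s|^2\,ds .
\end{equation}
Since $\xi$ is a multiplier, $\cL(z_t,\xi)\ge S\ge F(z)$. Together with \eqref{lower} and \eqref{upper}, this gives the main estimate
\begin{equation}\label{estimate}
c^2\int_M\cH(z)+\int_0^t\!\!\int_M\Big(\frac c2N_{t-s}v_s|\nabla\eta_s|^2+4v_s^{-5}|dv_s|^2\Big)ds\le Ct .
\end{equation}

Letting $t\to0$ yields $\int\cH(z)=0$. For any smooth $\xi'$, we may apply \eqref{weakDEC} to $(k,0)\pm\xi'$ with $k$ a large constant. It follows that $\Phi(z)=0$ in the sense of distributions.

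Furthermore, since $N_{t-s}\ge c$, \eqref{estimate} and \eqref{pointwise} provide a sequence of values $s\to0$ for which
\[
\int_M\Big(v_s|\nabla\eta_s|^2+v_s|\eta_s|^4+v_s^{-5}|dv_s|^2\Big)\le C .
\]
As $\nabla^2\sqrt{v_s}=\frac12\sqrt{v_s}\,(\nabla p_s+\frac12p_s\otimes p_s)$, the functions $\sqrt{v_s}$ are bounded in $H^2\subset C^{0,1/2}$. As $\int v_s^{-3}\le C$, the functions $v_s^{-3/2}$ are bounded in $H^1\subset L^6$. If $\delta=\min\sqrt{v_s}$ is small, then $\sqrt{v_s}\le C\delta$ on a ball of radius $\delta^2$, whence $C\ge\int v_s^{-9}\ge C^{-1}\delta^{-12}$. So $\delta$ is bounded below. Passing to the limit, we have shown that
\begin{equation}\label{H1}
C^{-1}\le v\le C,\qquad\|v\|_{C^{0,1/2}}+\|\eta\|_{H^1}\le C .
\end{equation}

\medskip
\noindent\textit{\textbf{Step 5.} The equation for the multiplier.}
By \eqref{H1}, $v_t\ge C^{-1}$ for all $t$. Lemma \ref{jensen} with $r=4$ gives
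\[
\int_M|\eta_t|^4\,dN\le C\int_MN_{t-s}v_s|\eta_s|^4\qquad\mbox{for every }s\in(0,t).
\]
Averaging in $s$ and using \eqref{pointwise} and \eqref{estimate}, we get
\begin{equation}\label{L4}
\int_M|\eta_t|^4\,dN\le C .
\end{equation}
By \eqref{lower} and \eqref{upper} we also have $\cL(z_t,\xi)\le F(z)+Ct$, so $z_t$ almost minimizes $\cL(\cdot,\xi)$. Let $\dot z$ be smooth with $\|\dot v\|_{C^1}+\|\dot A\|_{C^0}\le1$, and let $|\delta|\le\frac12\inf v$. From \eqref{exact}, Lemma \ref{key} and \eqref{L4},
\[
F(z)\le\cL(z_t+\delta\dot z,\xi)\le F(z)+Ct+\delta\Big(DF(z_t)\dot z-\int_M\langle\xi,D\Phi_{z_t}\dot z\rangle\Big)+C\delta^2 .
\]
Choosing $\delta=\pm\sqrt t$ for small $t$, we obtain
\begin{equation}\label{almost}
\Big|DF(z_t)\dot z-\int_M\langle\xi,D\Phi_{z_t}\dot z\rangle\Big|\le C\sqrt t .
\end{equation}
Expand this with \eqref{first}. By \eqref{L4}, all terms are bounded except possibly those containing $\Delta\dot v$ and $\dv\dot A$. Hence, for all smooth $\dot v$ and $\dot A$,
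\[
\Big|\int_M\Delta\dot v\,dN\Big|\le C\|\dot v\|_{C^1},\qquad\Big|\int_M\langle\dv\dot A,dX\rangle\Big|\le C\|\dot A\|_{C^0}.
\]
Since $W^{1,4}\subset C^0$, this bounds $\Delta N$ in $W^{-2,4/3}$ and $LX$ in $W^{-1,4/3}$. The symbols of $\Delta$ and $L$ are injective, so $\xi$ is a function and $\|\xi\|_{L^{4/3}}\le C$.

Now $\eta_t\to\eta$ in measure. By \eqref{L4}, $\int N|\eta|^4\le C$ and $\int N|\eta_t-\eta|^2\to0$. We may therefore let $t\to0$ in \eqref{almost}. Thus $(z,\xi)$ satisfies \eqref{adjoint}, and it is a weak solution of \eqref{CE}.

\medskip
\noindent\textit{\textbf{Step 6.} Regularity and compactness.}
Since $N\ge c$ and $|X|\le N$, equations \eqref{CEb} and \eqref{CEc} have the form
\[
LX=G_1,\qquad\Delta N=\dv G_2+G_3,
\]
with $|G_1|+|G_2|\le CN(1+|\eta|)$ and $|G_3|\le CN(1+|\eta|^2)$. By elliptic regularity, for $r,s\in(1,\infty)$,
\begin{equation}\label{gain}
N(1+|\eta|)\in L^r,\quad N(1+|\eta|^2)\in L^s,\quad\tfrac1s\le\tfrac1r+\tfrac13\quad\Longrightarrow\quad\xi\in W^{1,r}.
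\end{equation}
From $N\in L^{4/3}$ and $N|\eta|^4\in L^1$, H\"older's inequality allows $r=\frac{16}{13}$ and $s=\frac87$. Hence $\xi\in W^{1,16/13}\subset L^2$. Next, $\eta\in L^6$ by \eqref{H1}. If $\xi\in L^k$ with $k\ge2$, then \eqref{gain} applies with $\frac1r=\frac1k+\frac16$ and $\frac1s=\frac1k+\frac13$. We obtain successively $\xi\in L^3$, $\xi\in L^6$, $\xi\in L^k$ for all finite $k$, and finally $\xi\in W^{1,5}$. In particular $\xi$ and $\theta$ are H\"older continuous, and $\theta\geq C^{-1}$.

The equation $\cH=0$ gives $\Delta v\in L^3$, so $p\in L^k$ for all finite $k$. In \eqref{X}, the expression under the divergence on the right is then in every $L^k$, and the other two terms are in $L^5$. The $L^k$ theory of strongly elliptic systems with continuous coefficients gives $X\in W^{1,k}$, and so $A\in L^k$ by \eqref{A}, for all finite $k$. Returning to $\cH=0$, we get $v\in C^{1,\gamma}$ for some $\gamma>0$. Then \eqref{X}, \eqref{A} and \eqref{CEc} give in turn $X\in C^{1,\gamma}$, $A\in C^{0,\gamma}$ and $N\in C^{1,\gamma}$. By Lemma \ref{bootstrap}, $(z,\xi)$ is a smooth solution of \eqref{CE}.

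All the bounds in Steps 4--6 depend only on $c$ and the seed data, uniformly on compact sets of admissible seed data. By Step 3 they apply to every $c$-timelike solution. The compactness statement now follows from the Arzel\`a--Ascoli theorem, and Theorem \ref{main} is proved.\qed

\begin{Remark}
A cosmological constant $\Lambda\ge0$ adds the concave term $-\Lambda/v$ to $\cH$. Steps 1 and 3 are unaffected, apart from one more nonnegative term in \eqref{calibration}. So convexity and uniqueness also hold for the corresponding system with $\Lambda\geq 0$.
\end{Remark}

\section{Applications of Theorem \ref{main}}

In this section we prove the global parameterization and the continuation criterion.

\begin{proof}[Proof of Theorem \ref{chart}]
The preimages under $\Psi$ of given seed data are exactly the timelike solutions of \eqref{CE}. Hence (i) is a restatement of Theorem \ref{main}(iii).

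\medskip
\noindent\textit{Proof of (ii).}
By \eqref{adjoint}, two solutions with the same $z$ have lapse-shift pairs that differ by an element of $\cK(z)$. So $\Psi$ is injective on $\mathcal E_{\rm reg}$, and it is clearly continuous. Consider the map
\[
(v,A,N,X)\longmapsto\big(\Phi(z),\ DF(z)-D\Phi_z^*\xi\big),
\]
defined for $(v,N,X)\in C^{2,\gamma}$ and $A\in C^{1,\gamma}$ with $v>0$. Its tensor component takes values in $C^{1,\gamma}$, and the other components in $C^{0,\gamma}$. It depends smoothly on the unknowns and on $(g,m,b,B)\in C^{2,\gamma}\times C^{1,\gamma}\times C^{0,\gamma}\times C^{1,\gamma}$. Here we identify the trace-free tensors of nearby metrics by projection.

Linearize this map at a timelike solution. The tensor equation determines $\dot A$ algebraically, as in \eqref{A}. After substitution, we are left with a second order system for $(\dot v,\dot X,\dot N)$ whose principal part is triangular. Its diagonal blocks are nonzero multiples of $\Delta$, $\theta\dv L$ and $\Delta$. Scaling the off-diagonal blocks to zero preserves ellipticity, so the linearization is Fredholm of index $0$.

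Let $(\dot z,\dot\xi)$ be in its kernel. Then $D\Phi_z\dot z=0$. Pairing the linearization of \eqref{adjoint} with $\dot z$ and using \eqref{second}, we get
\[
\int_M\Big(\big(1+(n+1)v^{-n-2}\big)\dot v^2+|\dot A|^2+2v\,q_\xi(\dot\eta)\Big)=\int_M\langle\dot\xi,D\Phi_z\dot z\rangle=0 .
\]
By Lemma \ref{key}, $\dot z=0$. It follows that $\dot\xi\in\cK(z)$, so the linearization is invertible at regular solutions.

The implicit function theorem now gives solutions for all nearby seed data, depending continuously on them in the above norms. By Lemma \ref{bootstrap} these solutions are smooth, and the dependence is continuous in $C^\infty$. They are timelike, and they are regular by Lemma \ref{linear}(a). This proves (ii).

\medskip
\noindent\textit{Proof of (iii).}
Let $(z,\xi)$ be a regular timelike solution. By Lemma \ref{linear}(b) there is $\dot z$ with $D\Phi_z\dot z=(1,0)$. Then $z+\delta\dot z$ satisfies $\cH>|\cM|$ for small $\delta>0$, so the seed data are admissible. If $\xi'$ is any multiplier, then $\cL(z,\xi')=F(z)=S$. Thus $z$ minimizes $\cL(\cdot,\xi')$ and $D\Phi_z^*\xi'=DF(z)$. By Lemma \ref{linear}(a), $\xi'=\xi$.

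Conversely, suppose that the seed data are admissible and have exactly one multiplier $\xi$, which is $c$-timelike. By Theorem \ref{main}(iv), $(z_*,\xi)$ is a timelike solution. For $\xi'\in\cK(z_*)$ small, $(z_*,\xi+\xi')$ is also a timelike solution, so $\xi+\xi'$ is a multiplier. Hence $\cK(z_*)=\{0\}$.

\medskip
\noindent\textit{Proof of (iv).}
Openness follows from Lemma \ref{linear}(a). For density, let $\mathcal O$ be a nonempty open set of vacuum data having no KID and no conformal Killing vector field. Choose a point $(g,m,z)$ of $\mathcal O$ at which $\dim\cK$ is minimal. Then $\dim\cK$ is constant near this point. Let $\xi\in\cK(z)$; we show that $\xi=0$.

Let $\dot z$ be a smooth solution of $D\Phi_z\dot z=0$. By Proposition \ref{linstab}, there is a curve $(g^t,m^t,z^t)$ of vacuum data with initial velocity $(0,0,\dot z)$. Since $\dim\cK$ is constant, Lemma \ref{linear}(a), applied to orthonormal bases, provides $t_j\to0$ and $\xi_j\in\cK(z^{t_j})$ with $\xi_j\to\xi$. We have
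\[
\int_M\big\langle\xi_j,(D\Phi_{z^{t_j}}-D\Phi_z)\dot z\big\rangle=0,
\]
where $D\Phi_{z^{t_j}}$ is computed with $(g^{t_j},m^{t_j})=(g,m)+o(t_j)$ and acts on $\dot z$ after projection. Dividing by $t_j$ and using \eqref{second}, we obtain
\begin{equation}\label{taub}
\int_Mv\,q_\xi(\dot\eta)=0\qquad\mbox{whenever }D\Phi_z\dot z=0 .
\end{equation}

We test \eqref{taub} on high frequency waves. On a small open set, choose a function $u$ without critical points and a symmetric trace-free tensor $e$ with $|e|=1$ and $e(\nabla u,\cdot)=0$. This is possible because $n\ge3$. For $\phi$ supported in this set, let $w_\lambda=(0,\phi\cos(\lambda u)e)$. Then $D\Phi_zw_\lambda$ is $\cos(\lambda u)$ times a fixed smooth section, so it tends to $0$ in $H^{-1}$ as $\lambda\to\infty$. By Lemma \ref{linear}(b), we can correct $w_\lambda$ into a smooth solution of $D\Phi_z\dot z=0$, the correction tending to $0$ in $H^1\times L^2$. In the limit, \eqref{taub} gives $\int N\phi^2/v=0$.

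Since $\phi$ is arbitrary, $N\equiv0$. The tensor component of $D\Phi_z^*\xi=0$ then reads $L(v^nX)=0$. As $g$ has no conformal Killing vector field, $X\equiv0$. Thus $\mathcal O$ contains regular data.
\end{proof}

\begin{proof}[Proof of Corollary \ref{continuation}]
Since $\mathcal U$ is open, $T$ is well defined and positive. Uniqueness and continuity on $[0,T)$ follow from Theorem \ref{chart}(i) and (ii). If (i) fails, there are $c>0$ and $t_j\to T$ such that the solution for $s_{t_j}$ is $c$-timelike. By Theorem \ref{main}(iv), a subsequence converges to a timelike solution for $s_T$. It is not regular, because $s_T\notin\mathcal U$.
\end{proof}

\end{document}
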